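\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathfrak F}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dm}{\diamond}
\newcommand{\negl}{\mathrm{negl}}

\title{A superdiffusive invariance principle for the $2d$ self-repelling Brownian polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large-scale behaviour of the self-repelling Brownian polymer in the critical dimension $d=2$, in its stationary environment and at an arbitrary fixed coupling constant $\gamma$. We prove that
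$\mathbf E|X_t|^2\sim 2\gamma\pi^{-1/2}\,t\sqrt{\log t}$, which confirms the conjecture of T\'oth and Valk\'o and identifies the constant. Under the corresponding superdiffusive scaling, the polymer converges to a Brownian motion. The result is uniform over bounded couplings, so it contains the weak coupling invariance principle of Cannizzaro and Giles and all intermediate regimes. The proof builds an explicit corrector with bounded relative error, and then removes this error by solving spatially truncated cell problems.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction and related works}

The self-repelling Brownian polymer (SRBP) is a diffusion driven down the gradient of its own mollified occupation measure \cite{NRW,DR}. It is the continuum counterpart of the ``true'' self-avoiding walk of \cite{APP}. In dimension $d\ge3$ it is diffusive \cite{HTV}. In $d=1$ it is polynomially superdiffusive \cite{TTV}, and a version without mollification has been constructed in \cite{GG}.

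In $d=2$, T\'oth and Valk\'o \cite{TV} conjectured that the mean square displacement is of order $t\sqrt{\log t}$. They proved, in the sense of Laplace transforms, that it lies between $t\log\log t$ and $t\log t$. To our knowledge these are still the best bounds at fixed coupling. Cannizzaro and Giles \cite{CG} obtained an invariance principle when the coupling vanishes like $|\log\eps|^{-1/2}$ with the scaling parameter $\eps$. In that regime the diffusivity stays bounded.

More is known for other critical models. For the diffusion in the curl of the Gaussian free field, $\sqrt{\log t}$-superdiffusivity was obtained in \cite{CHT,CMOW} and a quenched invariance principle in \cite{ABK}. These works use that the drift is divergence free. Superdiffusive limit theorems also hold for the stochastic Burgers equation \cite{CMT,CKM} and the asymmetric exclusion process \cite{Mou}, which are anisotropic and have exponent $2/3$. Here we treat the SRBP at fixed coupling.

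\subsection{The model and main results}

\begin{assumption}
$V$ is a radial Schwartz function on $\R^2$ with $\hat V(k):=\int V(x)e^{-ik\cdot x}dx\ge0$ and $\int V=1$.
\end{assumption}

Let $\mathbb Q$ be the law of the centred Gaussian vector field $\omega$ with covariance $\partial^2_{ij}V*\frac1{2\pi}\log|\cdot|$, that is, of the gradient of a mollified Gaussian free field. For $\gamma>0$ and an independent Brownian motion $B$, the SRBP solves
\begin{equation}
dX_t=dB_t-\gamma\,\omega(X_t)\,dt-\gamma^2\Big(\int_0^t\nabla V(X_t-X_s)\,ds\Big)dt,\qquad X_0=0 .
\end{equation}
We write $\mathbb E^\omega$ for the expectation given $\omega$, and $\mathbf E$ for the annealed expectation. Set
\[
\varsigma_\gamma^2(t):=\sqrt{1+\tfrac{\gamma^2}{\pi}\log(1+t)} .
\]

\begin{theorem}\label{thm:main}
Let $\gamma_0>0$, let $\gamma=\gamma(\eps)\in(0,\gamma_0]$ be arbitrary, and put
$X^\eps_t:=\eps X_{t/\eps^2}/\varsigma_\gamma(\eps^{-2})$. As $\eps\to0$, the finite dimensional distributions of $X^\eps$ given $\omega$ converge in $\mathbb Q$-probability to those of a standard planar Brownian motion. Under the annealed law the convergence holds in $C([0,T],\R^2)$ for every $T$, and all moments of $X^\eps_t$ converge. In particular, for every fixed $\gamma>0$,
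\begin{equation}
\lim_{t\to\infty}\frac{\mathbf E|X_t|^2}{t\sqrt{\log t}}=\frac{2\gamma}{\sqrt\pi}.
\end{equation}
\end{theorem}

\begin{remark}
For $\gamma^2=\alpha^2/\log(1+\eps^{-2})$ we recover the invariance principle of \cite{CG}. The diffusivity there reads $\sqrt{1+4\pi\alpha^2}$, because its Fourier computations correspond to $\int V=(2\pi)^2$. Multiplying $V$ by a constant is the same as multiplying $\gamma^2$ by it. We do not prove almost sure convergence or a rate, and we do not treat the initial condition $\omega=0$.
\end{remark}

Let us describe the argument informally. The diffusivity $D$ generated by the scales below $e^\ell$ should obey $D'=g/D$, with $g=\gamma^2/4\pi$. We first turn this flow into an explicit approximate corrector. The construction combines the recursive ansatz of \cite{CG}, and the cancellation in the ``nuisance region'' found there, with scale-by-scale two-scale expansions as in \cite{CMOW,MOW}. At fixed $\gamma$ the relative error of this corrector, which we call its \emph{defect}, is bounded but not small. It is created at the microscopic scale and the flow conserves it.

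The main step shows that the defect can be lowered by a definite amount whenever $\ell$ is multiplied by $21$. Iterating the decrease of a homogenisation error across scales is in the spirit of \cite{ABK}, but the mechanism is different. We solve the cell problem on configurations of bounded diameter. The error of this solution is not small, but it lives on configurations which the old error does not charge. A small multiple of the solution therefore gives a first order gain at a second order cost.

\subsection{Structure of the paper}

Section~\ref{sec:2} reduces the central limit theorem to the existence of correctors with small defect. Section~\ref{sec:3} constructs correctors with bounded defect, and Section~\ref{sec:4} lowers the defect. Section~\ref{sec:5} proves moment bounds and Theorem~\ref{thm:main}. Appendix~\ref{app} contains the integral estimates.

\subsection*{Notation and Wiener space analysis}

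Throughout,
\[
L=\log(1/\eps),\quad \lambda=\eps^2,\quad m=L^{1/10},\quad M=\lfloor\log^2L\rfloor,\quad g=\gamma^2/4\pi,
\]
and all objects are families indexed by $L\to\infty$. A quantity is \emph{moderate} if it is $O(L^C)$ for some $C$. It is \emph{negligible}, written $\negl$, if it is $O(\exp(-L^c))$ for some $c>0$. Constants in $\lesssim$ depend only on $V$ and $\gamma_0$ unless stated otherwise. Fix a smooth nonincreasing $\beta$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $\beta_s(k)=\beta(\log\frac1{|k|}-s)$ and $\hat k=k/|k|$.

Let $\F=\bigoplus_n\F_n$ be the symmetric Fock space over $L^2(\R^2,dk)$, identified with the $L^2$ space of a planar white noise. Kernels are functions of the \emph{momenta} $k_i$ of $n$ particles, and their Fourier transforms are functions of the \emph{positions} $x_i$. The \emph{order} of a vector is its highest chaos. Orders are moderate unless stated otherwise. We write $\Omega$ for the vacuum, $a_k^*,a_k$ for the creation and annihilation operators, $\dm$ for the Wick product, and $P$ for multiplication by $\sum_ik_i$. Put
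\[
w(k)=\frac{\gamma}{2\pi}\sqrt{\hat V(k)},\qquad v(k)=w(k)\hat k,\qquad f_s=v\beta_s,\qquad a^*=a^*(v),\qquad a=a(v).
\]
We regard $v$ and $f_s$ also as $\R^2$-valued elements of $\F_1$. Then $\gamma\omega(x)=ie^{ix\cdot P}v$, and $L^2(\mathbb Q)$ consists of the kernels supported in $\{\hat V>0\}^n$. The projection $\mathcal E$ onto this subspace is a conditional expectation and commutes with $P$, $a$ and $a^*$.

For $q\in\R^2$ we use the norms
\[
\|\psi\|_{\pm,q}=\|(\lambda+\tfrac12|P+q|^2)^{\pm1/2}\psi\|,\qquad
[Y]^2=\|Y\|^2+\sup_{E\subset\R^2}|E|^{-1}\|\1_E(P)Y\|^2 .
\]
We drop $q$ when $q=0$, and add a superscript $(\mu)$ when $\lambda$ is replaced by $\mu$. Clearly $\|Y\|_{-,q}\lesssim\sqrt L\,[Y]$. We write $\psi\approx\psi'$ if $\|\psi-\psi'\|=\negl$, and $\psi\simeq\psi'$ if $\|\psi-\psi'\|_-=\negl$.

If $\psi$ has order $n$, Cauchy--Schwarz gives
\begin{equation}\label{eq:CS}
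\|\1_E(P)a^*(u)\psi\|^2\le(n+1)\int|u(k)|^2\|\1_E(P+k)\psi\|^2dk .
\end{equation}
The factor $n+1$ can be dropped if the created particle is identifiable from the resulting configuration. Hence
\begin{gather}
[a^*(u)\psi]\lesssim\sqrt{n+1}\,\min\{(\|u\|_2+\|u\|_\infty)\|\psi\|,\ \|u\|_2[\psi]\},\label{eq:cre}\\
\|a^*\psi\|_{-,q}\lesssim\sqrt{(n+1)L}\,\|\psi\|,\qquad \|a\psi\|\lesssim\sqrt{nL}\,\|\psi\|_{+,q}.\label{eq:sec}
\end{gather}
In the same way, if one of $h,Y$ has order $O(M)$, then
\begin{equation}\label{eq:wick}
\|h\dm Y\|\le\Lambda\|h\|\|Y\|,\qquad[h\dm Y]\le\Lambda\|h\|[Y],\qquad\Lambda=e^{O(\log^3L)} .
\end{equation}
Multiplication by $\Lambda$ preserves negligibility.

For $1\le R\le e^L$, let $\F(R)$ consist of the vectors orthogonal to $\Omega$ whose positions all satisfy $|x_i|\le R$. Let $\Pi_R$ be the projection onto nonempty configurations with $\max|x_i-x_j|\le2R$. It commutes with $P$. A function $u$ on $\R^2$ whose Fourier transform is supported in a disc of radius $R$ satisfies $\|u\|_\infty+R^{-1}\|\nabla u\|_\infty\lesssim R\|u\|_2$. Applying this to one variable, with the others fixed, gives three facts for vectors of order $n$.
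\begin{itemize}
\item[(U1)] If $Y\in\F(R)$, then $[Y]\lesssim R\|Y\|$, and therefore $\|Y\|\lesssim R\|PY\|$.
\item[(U2)] If $Y=\Pi_RY$ has no first chaos, its part with some momentum in a given disc of radius $\kappa$ has relative size $O(\sqrt n\kappa R)$, both in $\|\cdot\|$ and in $[\cdot]$.
\item[(U3)] If $h$ is supported on $|P|\le\kappa$, its part with some $|x_i|\le R$ has norm $O(\sqrt n\kappa R\|h\|)$. Also $\|ah\|\lesssim\sqrt n\kappa\|h\|$.
\end{itemize}

Since $\hat V\ge0$ is Schwartz, $w$ is Lipschitz with rapidly decaying gradient. Let $v^R$ be $v$ with a smooth radial cutoff to $|x|\le R$ in position space. Then $\|v-v^R\|_2\lesssim\sqrt L/R$ and $|v-v^R|(k)\lesssim\min\{1,(R|k|)^{-1}\}$. For $R'\ge e^mR$ it follows that
\begin{equation}\label{eq:trunc}
[a^*(v-v^{R'})\psi]\le\negl\|\psi\|\quad(\psi\in\F(R)),\qquad
[\Pi_Ra^*(v-v^{R'})\psi]\le\negl\|\psi\|\quad(\psi\perp\Omega).
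\end{equation}
The first bound is \eqref{eq:cre} with (U1). For the second, use \eqref{eq:cre} on $|k|>e^{-m/2}/R$ and the adjoint of (U2) on the complement.

Finally, let $\vartheta$ be the Fourier transform of a smooth radial probability density supported in the unit disc. For $F\perp\Omega$ we write
\begin{equation}\label{eq:newton}
\begin{gathered}
F=F_0+P\cdot K,\qquad F_0=\vartheta(RP)F,\qquad K=\frac{P}{|P|^2}(1-\vartheta(RP))F,\\
R\|F_0\|+\|K\|\lesssim\|(R^{-2}+P^2)^{-1/2}F\| .
\end{gathered}
\end{equation}
By Newton's theorem both multipliers average translations by at most $R$. So $F_0,K\in\F(2R)$ whenever $F$ is supported on $|x_i|\le R$.

\section{From local correctors to the central limit theorem}\label{sec:2}

\subsection{The environment seen by the particle}

We recall the following facts from \cite[Sections 2.1, 2.2 and 6.1]{CG}; see also \cite{HTV,TV}. The process
\[
\eta_t(x)=\omega(x+X_t)+\gamma\int_0^t\nabla V(x+X_t-X_s)\,ds
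\]
is Markov and preserves $\mathbb Q$, and $X_t=B_t-\gamma\int_0^t\eta_s(0)ds$. Let $\mathcal C$ be the set of $F\in L^2(\mathbb Q)$ of finite order with $P^2F\in\F$. For $F\in\mathcal C$,
\begin{equation}\label{eq:ito}
dF(\eta_t)=-HF(\eta_t)\,dt+iPF(\eta_t)\cdot dB_t,\qquad H=\tfrac12P^2+P\cdot a-a^*\cdot P .
\end{equation}
The time reversed process has generator $-H^*$, and its Dynkin martingales have brackets of the same form. We also use the It\^o trick, which originates in \cite{GJ}. For centred $F$ of order $n$ and $t=1/\lambda$,
\begin{equation}\label{eq:trick}
\Big\|\int_0^tF(\eta_s)ds\Big\|_{L^p}\lesssim_{p,n}\sqrt t\,\|F\|_-,\qquad\text{uniformly in $n$ if }p=2 .
\end{equation}

Let $H_q$ be $H$ with $P$ replaced by $P+q$. By It\^o's formula, the contraction semigroup $T^q_tF=\mathbb E^\omega[e^{iq\cdot X_t}F(\eta_t)]$ on $L^2(\mathbb Q)$ has generator $-H_q$ on $\mathcal C$. For vectors of finite order,
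\begin{equation}\label{eq:coer}
\operatorname{Re}\la\psi,(\lambda+H_q)\psi\ra=\|\psi\|_{+,q}^2,\qquad\|H_q\psi\|_{-,q}\lesssim\sqrt{(n+1)L}\,\|\psi\|_{+,q}.
\end{equation}
As in \cite{LQSY}, we will truncate resolvent equations in the chaos.

\begin{lemma}\label{lem:gal}
Let $\mu\ge\lambda$. Let $\Pi$ be an orthogonal projection commuting with $P$ and with the chaos decomposition, whose range has order $N$, not necessarily moderate. If $F=\Pi F$ has order at most $N/2$, then $(\mu+\Pi H_q\Pi)W=F$ has a unique solution $W=\Pi W$, and
\[
\|W\|^{(\mu)}_{+,q}\le\|F\|_{-,q}^{(\mu)},\qquad\|W_N\|^{(\mu)}_{+,q}\lesssim e^{-c\sqrt{N/L}}\|F\|^{(\mu)}_{-,q}.
\]
The same holds with $v^R$ in place of $v$.
\end{lemma}

\begin{proof}
Existence and the first bound follow from \eqref{eq:coer} and Lax--Milgram. Let $t_n=\sum_{j\ge n}(\|W_j\|_{+,q}^{(\mu)})^2$. For $n>N/2$, test the equation with $\sum_{j\ge n}W_j$ and use \eqref{eq:sec}:
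\[
t_n=\operatorname{Re}\la W_n,a^*\cdot(P+q)W_{n-1}\ra\lesssim\sqrt{NL}\,(t_{n-1}-t_{n+1}).
\]
Thus $t_{n+1}\le(1-c/\sqrt{NL})\,t_{n-1}$, and we iterate.
\end{proof}

\subsection{Local observables and two-scale expansions}

\begin{definition}
Let $0\le\ell\le\ell_*:=L-L^{1/4}$. An \emph{$\ell$-local flux} is a vector of moderate norm within negligible distance of $\F(R)$, for some $R=e^{\ell+O(m)}$. An \emph{$\ell$-local charge} is defined in the same way with the norm $[\cdot]$. An \emph{$\ell$-local potential} is a vector $\psi\perp\Omega$ such that $P\psi$ is an $\ell$-local flux and $\|\psi\|\le e^{\ell+O(m)}$.
\end{definition}

A local potential is within negligible $\|\cdot\|_+$-distance of some $\F(R)$ with $R=e^{\ell+O(m)}$. Indeed, a smooth cutoff of all positions at $R$ has a commutator with $P$ of norm $O(n/R)$. By \eqref{eq:trunc}, $a^*$ maps local fluxes to local charges. A multiplier $u(P)$ maps $\ell$-local charges to $\ell$-local fluxes if $\|u\|_2$ is moderate and the Fourier transform of $u$ has negligible $L^2$ norm outside a disc of radius $e^{\ell+O(m)}$. Wick products as in \eqref{eq:wick} preserve locality, and $f_\ell$ is an $\ell$-local charge.

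\begin{lemma}\label{lem:flux}
Let $\psi,J,Y$ be an $\ell$-local potential, flux and charge, with $H\psi\simeq Y+P\cdot(J+J')$. Suppose that $\|J'\|$ is moderate and that $\1_{|P|\le\kappa}J'\approx0$ for some $\kappa=e^{-\ell-O(m)}$. Then $J'':=P|P|^{-2}(P\cdot J')$ is an $\ell$-local flux. Moreover, after negligible changes of $\psi$, $J+J''$ and $Y$ in their respective norms, all three lie in some $\F(R)$ with $R=e^{\ell+O(m)}$, and $[H\psi-Y-P\cdot(J+J'')]=\negl$.
\end{lemma}

\begin{proof}
By \eqref{eq:coer} we may assume $\psi,J,Y\in\F(R_0)$, with $1/\kappa\le R_0=e^{\ell+O(m)}$. Let $R=e^mR_0$. The vector $F=H\psi-Y-P\cdot J+a^*(v-v^R)\cdot P\psi$ is supported on $|x_i|\le R$, and $F\simeq P\cdot J'$ by \eqref{eq:trunc}. Since $R^{-2}\ge\lambda$, the decomposition \eqref{eq:newton} satisfies $RF_0\approx0$ and $K\approx J''$. Finally $[F_0]=\negl$ by (U1).
\end{proof}

The next lemma says that a slowly varying factor does not interact with a local one.

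\begin{lemma}[Two-scale expansion]\label{lem:two}
Let $\psi,J,Y$ be an $\ell$-local potential, flux and charge, with $H\psi\simeq Y+P\cdot J$. Let $h$ have moderate norm and be supported on $|P|\le\kappa=e^{-\ell-Cm}$, with $C$ large enough. Assume that either $h$, or each of $\psi,J,Y$, has order $O(M)$. Then for $|q|\le\kappa$,
\begin{equation}\label{eq:two}
\big\|H_q(h\dm\psi)-h\dm Y-(P+q)\cdot\big(h\dm J+\la v,\psi\ra h\big)\big\|_{-,q}=\negl .
\end{equation}
If $h'$ and $J'$ satisfy the same assumptions as $h$ and $J$, then
\begin{equation}\label{eq:tensor}
\la h\dm J,h'\dm J'\ra=\la h,h'\ra\la J,J'\ra+\negl .
\end{equation}
If $h$ is an $\ell'$-local flux with $\ell'\ge\ell$, then $h\dm\psi$ is an $\ell'$-local potential.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flux} with $J'=0$, we may assume that $\psi,J,Y\in\F(R)$ with $\kappa R\le e^{-m}$, and that $Y'=H\psi-Y-P\cdot J$ has $[Y']=\negl$. Set $K=\frac12P\psi+a\psi-\la v,\psi\ra\Omega$. This vector lies in $\F(R)$ and has moderate norm. Both $P$ and $a$ are derivations of $\dm$, so the vector in \eqref{eq:two} equals
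\[
h\dm Y'+\big((P+q)h\big)\dm(K-J)-a^*\cdot\big(((P+q)h)\dm\psi\big)+(P+q)\cdot\Big(\big(\tfrac12(P+q)h+ah\big)\dm\psi\Big).
\]
By (U1) and (U3), $[K-J]+\|\psi\|\le RL^{O(1)}$ and $\|(P+q)h\|+\|ah\|\le\kappa L^{O(1)}$. By \eqref{eq:cre} and \eqref{eq:wick}, the first three terms are negligible in $[\cdot]$ and the last is negligible in $\|\cdot\|_{-,q}$. The same bounds give $P(h\dm\psi)\approx h\dm P\psi$, which proves the last claim.

For \eqref{eq:tensor}, expand the scalar product into contractions, whose total weight is $e^{O(\log^3L)}$. Every term other than the displayed one contracts a variable of $h$ with one of $J'$, or a variable of $h'$ with one of $J$. It is therefore negligible by (U3).
\end{proof}

\subsection{A criterion for the central limit theorem}

From now on, potentials, fluxes and charges carry a direction index $e\in\{1,2\}$. They have real kernels and are covariant under $O(2)$, and all our constructions preserve these properties. Norms and scalar products refer to $e=1$. By covariance $\la J^e,J^{e'}\ra=\delta_{ee'}\|J\|^2$ and $\la v^e,\chi^{e'}\ra=\delta_{ee'}\la v,\chi\ra$. For a matrix $G$ we write $(G\dm\chi)^e=\sum_jG^e_j\dm\chi^j$.

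\begin{definition}
An \emph{$\ell$-corrector} is a pair $(\chi,J)$ of an $\ell$-local potential and an $\ell$-local flux such that
\[
H\chi\simeq f_\ell+P\cdot J .
\]
Its \emph{diffusivity} is $D=\frac12+\la v,\chi\ra$, which we require to be positive. Its \emph{defect} is $\delta=\|J\|^2/D$.
\end{definition}

\begin{theorem}\label{thm:crit}
Let $D_*=(\frac14+2gL)^{1/2}$. Suppose that for every $\theta\in(0,1)$ there are $\ell_*$-correctors with $|D/D_*-1|\le\theta$ and $\delta\le\theta$ for all large $L$. Then the finite dimensional distributions of $X^\eps$ converge as stated in Theorem~\ref{thm:main}.
\end{theorem}

\begin{proof}
Note that $2D_*\sim\varsigma^2_\gamma(\eps^{-2})$. Fix $\xi\in\R^2$, and let $q=\xi\sqrt{\lambda/2D_*}$ and $\tilde U=\Omega+q\cdot\chi$. Then $\tilde U\approx\Omega$. We have $H_q\Omega=\frac12|q|^2\Omega-q\cdot v$ and $\|v-f_{\ell_*}\|_{-,q}^2\lesssim\gamma^2L^{1/4}=o(D_*)$. So \eqref{eq:two} with $h=\Omega$ yields
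\[
(\lambda+H_q)\tilde U=(\lambda+D|q|^2)\Omega+r,\qquad\|r\|_{-,q}^2\lesssim\lambda|\xi|^2(\theta+o(1)).
\]
Apply Lemma~\ref{lem:gal} with $\Pi$ the projection onto orders at most $N$, and $N$ very large. It gives $U\in L^2(\mathbb Q)$ with $\|(\lambda+H_q)U-(\lambda+D|q|^2)\Omega\|=o(\lambda)$. This equation and the identity $P\cdot a=a\cdot P-a(k\cdot v)$ show that $U\in\mathcal C$.

By \eqref{eq:coer}, $\|U-\Omega\|\lesssim_\xi\sqrt\theta+o(1)$. The equation for $U$ then gives the same bound for $\|(\lambda^{-1}H_q-\frac12|\xi|^2)U\|$. By Duhamel's formula, and since $\theta$ is arbitrary,
\[
\|T^q_{t/\lambda}\Omega-e^{-t|\xi|^2/2}\Omega\|\to0\qquad\text{for all }t\ge0 .
\]
By the Markov property, the joint characteristic function of finitely many increments, given $\omega$, is a product of such contractions applied to $\Omega$. It therefore converges in $L^2(\mathbb Q)$ to the Gaussian one.
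\end{proof}

\section{A first family of correctors}\label{sec:3}

Let $0\le b\le b'\le\ell_*$ and $D_0\ge\frac12$. Define
\[
D(s)=\big(D_0^2+2g(s-b)_+\big)^{1/2},\qquad\alpha(k)=\frac{(\beta_{b'}-\beta_b)(k)}{D(\log\frac1{|k|})} .
\]
Let $\zeta:\R\to[0,1]$ be smooth, equal to $0$ below $10$ and to $1$ above $20$. A state of total momentum $q$ creates a particle of momentum $k$ with amplitude
\begin{equation}\label{eq:amp}
c(k,q)=w(k)|k|\,\varpi_q(k+\tfrac q2),\qquad\varpi_q(z)=\frac{q\cdot z}{|z|^4}\,\alpha(z)\,\zeta\Big(\frac{|z|}{|q|}\Big).
\end{equation}
For $|k|\gg|q|$ this is close to $q\cdot v(k)/(D|k|^2)$. The shift by $q/2$ makes the nuisance cancellation exact at zero total momentum. With $q_j=k_1+\dots+k_j$, set
\[
A_n=\frac{v(k_1)\alpha(k_1)}{|k_1|^2}\prod_{j=2}^nc(k_j,q_{j-1}),\qquad
\phi=\sum_{n=1}^M\int A_n\,a^*_{k_1}\cdots a^*_{k_n}\Omega\,dk_{1:n},
\]
and $G^e_j=\delta_{ej}\Omega+P_j\phi^e$. On the support of $A_n$ we have $|k_{j+1}|\ge8|k_j|$. The following is proved in Appendix~\ref{app}.

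\begin{proposition}\label{prop:chain}
The vector $\phi$ is a $b'$-local potential, $\|G\|^2\lesssim D(b')/D_0$, and $\la v,\phi\ra=D(b')-D_0+O(\gamma^2)$. Moreover
\begin{equation}\label{eq:chain}
H\phi+(D_0-\tfrac12)P^2\phi=f_{b'}-G\dm f_{b-5}+P\cdot J',
\end{equation}
where $\|J'\|^2\lesssim\gamma^2D(b')/D_0$ and $\1_{|P|\le e^{-b'-m}}J'\approx0$. If $\gamma\asymp1$ and $b\asymp D_0^2\asymp L$, then
\begin{equation}\label{eq:prod}
\Big\|G-\sum_{n\ge0}\int_{|k_1|<\dots<|k_n|}\prod_{i=1}^n\frac{w(0)\alpha(k_i)}{|k_i|}\,\hat k_i\hat k_i^T\;a^*_{k_1}\cdots a^*_{k_n}\Omega\,dk_{1:n}\Big\|\to0 .
\end{equation}
\end{proposition}

\begin{corollary}\label{cor:first}
For every $\ell\in[0,\ell_*]$ there is an $\ell$-corrector of order at most $M+1$ with
\[
D=(\tfrac14+2g\ell)^{1/2}+O(\gamma^2),\qquad\|P\chi\|^2\lesssim D,\qquad\delta\lesssim\gamma^2 .
\]
It lies in $L^2(\mathbb Q)$, its equation holds exactly, and $J=P|P|^{-2}(P\cdot J)$.
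\end{corollary}

\begin{proof}
Take $b=0$, $b'=\ell$, $D_0=\frac12$ and $\chi=\phi$. In $G\dm f_{-5}$ the new momentum dominates all the others, so $\||P|^{-1}G\dm f_{-5}\|\lesssim\gamma\|G\|$. Conclude by \eqref{eq:chain} and Lemma~\ref{lem:flux}.
\end{proof}

The same construction extends any corrector to larger scales without changing its defect.

\begin{corollary}\label{cor:ext}
Let $\gamma\asymp1$ and $\ell=\tau L$ with $\tau>0$ fixed. Let $(\chi,J)$ be an $\ell$-corrector with diffusivity $D_0\asymp\sqrt\ell$ and bounded defect $\delta$. Take $b=\ell+Cm$ with $C$ large, and let $G_s$ be $G$ for $b'=s$. For $2\ell\le s\le\ell_*$ there is an $s$-corrector $(\chi_s,J_s)$ with diffusivity $D(s)+O(1)$ such that
\begin{equation}\label{eq:ext}
\|J_s-G_s\dm J\|^2=O(m),\qquad\la J_s,J_{s'}\ra=\delta D(s)+o(\sqrt L)\quad(s\le s').
\end{equation}
In particular its defect is $\delta+o(1)$.
\end{corollary}

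\begin{proof}
Let $\chi_s=\phi+G_s\dm\chi$. By \eqref{eq:two},
\[
H(G_s\dm\chi)\simeq G_s\dm f_\ell+P\cdot(G_s\dm J)+(D_0-\tfrac12)P^2\phi .
\]
Add this to \eqref{eq:chain}. In the leftover $G_s\dm(f_\ell-f_{b-5})$ the new momentum dominates and ranges over $O(m)$ dyadic shells. So $|P|^{-1}$ applied to it has squared norm $O(m)$. Lemma~\ref{lem:flux} now gives the corrector and the first bound. The first chaos of $\chi_s$ is that of $\phi+\chi$, which gives the diffusivity. Since $w(0)^2\int_0^{2\pi}\hat k\hat k^T=g\,\mathrm{Id}$, \eqref{eq:prod} yields
\[
\la G_s,G_{s'}\ra=\exp\Big(\int_b^sgD^{-2}\Big)+o(1)=D(s)/D_0+o(1).
\]
The second formula follows from \eqref{eq:tensor} and $\|J\|^2=\delta D_0$.
\end{proof}

\section{Lowering the defect}\label{sec:4}

In this section $\gamma\in[\gamma_1,\gamma_0]$ with $\gamma_1>0$, and $\ell=\tau L$ with $\tau\in(0,\frac1{42}]$ fixed. Constants in $\lesssim$ and $\asymp$ may depend on $\gamma_1$ and on the number $\delta_*$ below. They do not depend on $\tau$, once $L$ is large enough.

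\begin{proposition}\label{prop:improve}
For every $\delta_*$ there is $c>0$, independent of $\tau$, with the following property. Let $(\chi,J)$ be an $\ell$-corrector with diffusivity $D_0$ and defect $\delta\le\delta_*$, where $D_0^2/(2g\ell)\in[\frac12,2]$. Then there is a $21\ell$-corrector with diffusivity $D'$ and defect $\delta'$ such that
\[
D'^2/(42g\ell)\in[\tfrac12,2],\qquad\delta'\le\delta-c\delta^2+o(1).
\]
\end{proposition}

Fix such a corrector, and let $\chi_s,J_s,G_s,D(s)$ be as in Corollary~\ref{cor:ext}. A bar denotes the average over the integers $s\in[2\ell,3\ell]$.

A configuration of momenta is \emph{$j$-marked} if, after discarding at most $j$ of them, the remaining family $S$ is nonempty and
\[
\Big|\sum_{k\in S}k\Big|\le\min\Big\{e^{-2\ell},\ \tfrac12\max_{k\in S}|k|\Big\}.
\]
A flux or charge is $j$-marked if it is supported on such configurations, up to a negligible error in its norm. Multipliers in $P$ preserve this support, and creating a particle raises $j$ by one.

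\begin{lemma}\label{lem:mark}
If $Z$ is $2M$-marked and has moderate norm, then $\la G_{21\ell}\dm J,Z\ra=\negl$.
\end{lemma}

\begin{proof}
We may assume $J\in\F(R)$ with $R=e^{\ell+O(m)}$. There are $e^{O(\log^3L)}$ choices of $S$. The momenta in $G_{21\ell}$ grow by factors of at least $8$, so $S$ must contain a variable of $J$. Given all the other variables, this one is confined to a disc of radius $e^{-2\ell}$. As in (U1), this gains a factor $Re^{-2\ell}$.
\end{proof}

\subsection{A truncated cell problem}

\begin{lemma}\label{lem:cell}
There are a $4\ell$-local potential $W$ and $4\ell$-local charges $Y',Y''$ without first chaos such that
\[
HW\simeq-P\cdot\bar J+Y'+Y'',\qquad[Y']\lesssim1,\qquad[Y'']=o(1),
\]
and $Y'$ is $1$-marked. Moreover $\sigma:=\la v,W\ra$ satisfies $-\bar D-o(\sqrt\ell)\le\sigma\lesssim\sqrt\ell$.
\end{lemma}

\begin{proof}
\emph{Step 1. The problem at scale $s$.} We may assume $\chi_s,J_s\in\F(R)$, where $R=e^{s+Cm}$ and $C$ does not depend on $s$. Set
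\[
R_1=e^mR,\qquad R_2=e^{3m}R,\qquad\mu=R^{-2}e^{-2\sqrt\ell}.
\]
Let $\Pi$ be $\Pi_R$ restricted to orders at most $N$, with $N$ a large power of $L$. Let $\tilde H$ be $H$ with $v^{R_1}$ in place of $v$. By Lemma~\ref{lem:gal}, the equation $(\mu+\Pi\tilde H\Pi)W_s=-P\cdot J_s$ has a solution with
\begin{equation}\label{eq:energy}
\mu\|W_s\|^2+\|PW_s\|^2\lesssim\|J_s\|^2\lesssim\sqrt\ell,
\end{equation}
and its $N$-th chaos is negligible in $\|\cdot\|_+$. By the second bound in \eqref{eq:trunc} and its adjoint, $\Pi(H-\tilde H)W_s\simeq0$. Removing a particle does not increase the diameter, so
\begin{equation}\label{eq:Ws}
HW_s\simeq-P\cdot J_s-\mu W_s-(1-\Pi_R)\,a^*\cdot PW_s .
\end{equation}

\emph{Step 2. The mass term.} The vector
\[
F:=(\mu+\tfrac12P^2)W_s=-P\cdot\big(J_s+a(v^{R_1})W_s\big)+\Pi a^*(v^{R_1})\cdot PW_s
\]
is supported on $|x_i|\le3R_1$. By \eqref{eq:energy}, $(\|F\|_-^{(\mu)})^2\lesssim\sqrt\ell$. Write $F=F_0+P\cdot K$ as in \eqref{eq:newton}, with radius $3R_1$.

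Let $\rho$ be the density of the measure $E\mapsto\|\1_E(P)F_0\|^2$. It has mass $O(L/R_1^2)$, and its Fourier transform $\la F_0,e^{iz\cdot P}F_0\ra$ is supported on $|z|\lesssim R_1$. Hence $\|\rho\|_\infty\lesssim L$ and $\|\nabla\rho\|_\infty\lesssim LR_1$. So $\rho=\rho(0)+\negl$ on $|p|\le\kappa:=e^{-2m}/R$, and
\[
\sqrt\ell\gtrsim\int_{|p|\le\kappa}\frac{\rho(p)}{\mu+|p|^2}\,dp\gtrsim(\rho(0)-\negl)\sqrt\ell .
\]
Thus $\rho(0)\lesssim1$.

Now $\mu W_s=\mu(\mu+\frac12P^2)^{-1}F$. By (U1), the contribution of $P\cdot K$ has $[\cdot]$-norm $O(\sqrt\mu R_1L)=\negl$. The contribution of $F_0$ is negligible on $|P|>\kappa$. The multiplier is convolution with a probability density which decays exponentially at scale $\mu^{-1/2}$. Therefore $\mu W_s$ is an $(s+\sqrt\ell)$-local charge with
\[
[\mu W_s]\lesssim1,
\]
supported on $|P|\le\kappa$ up to a negligible error. The first chaos of $F$ has the form $P\cdot K_1$, with $K_1\in\F(3R_1)$ of moderate norm. So the first chaos of $\mu W_s$ is negligible, and we discard it. By (U2) we may also assume that all momenta in $\mu W_s$ exceed $e^{-m}/R$. Hence $\mu W_s$ is $0$-marked.

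\emph{Step 3. The creation term.} Split $PW_s=T'+T''$, with $T'=\vartheta(R_2P)^2PW_s$. We have
\[
T'=\frac{P\,\vartheta(R_2P)}{\mu+\frac12P^2}\;\vartheta(R_2P)F,\qquad
T''\approx\frac{2P}{|P|^2}\big(1-\vartheta(R_2P)^2\big)F,
\]
where the error in the second formula is $O(\mu R_2\|W_s\|)$. By \eqref{eq:newton} and (U1), $\vartheta(R_2P)F$ is an $s$-local charge, so $T'$ is an $(s+\sqrt\ell)$-local flux. By Newton's theorem, $T''$ is an $s$-local flux. In particular $W_s$ is a $4\ell$-local potential.

Up to negligible errors, $T'$ is supported on $|P|\le\kappa$ and has no first chaos, the latter because $[K_1]/R_2=\negl$. So $T'$ is $0$-marked, as in Step 2. Next, $\Pi_Ra^*(v^{R_1})\cdot T'$ depends only on the part of $T'$ with all $|x_i|\le3R_1$, which is negligible by (U3). Together with \eqref{eq:trunc} this gives $[\Pi_Ra^*\cdot T']=\negl$. Hence $(1-\Pi_R)a^*\cdot T'$ is $1$-marked.

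For any $T=\Pi_RT$ we have
\begin{equation}\label{eq:diam}
[(1-\Pi_R)a^*\cdot T]\lesssim\|T\|,
\end{equation}
with no dependence on the order. Indeed, consider a configuration of diameter larger than $2R$. A particle whose removal brings the diameter to at most $2R$ belongs to every diametral pair, so there are at most two such particles. All these conditions commute with $P$. So \eqref{eq:CS} holds with $2$ in place of $n+1$, which gives \eqref{eq:diam}.

\emph{Step 4. Averaging.} Let $W$ be the average of the $W_s$, and let
\[
Y'=-\overline{\mu W_s+(1-\Pi_R)a^*\cdot T'},\qquad Y''=-\overline{(1-\Pi_R)a^*\cdot T''}.
\]
Up to negligible errors, $(1-\Pi_R)a^*\cdot T'$ lives on diameters in $[e^s,e^{s+\sqrt\ell+O(m)}]$, and $(1-\Pi_R)a^*\cdot T''$ lives on diameters in $[e^s,e^{s+O(m)}]$. As $s$ varies, these intervals overlap $O(\sqrt\ell)$ and $O(m)$ times respectively. The diameter commutes with $P$. So \eqref{eq:energy} and \eqref{eq:diam} give
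\[
[Y']^2\lesssim1+\frac{\sqrt\ell}{\ell}\sqrt\ell\lesssim1,\qquad[Y'']^2=O\Big(\frac m\ell\sqrt\ell\Big)=o(1).
\]

\emph{Step 5. The bounds on $\sigma$.} Let $U$ be either $\chi_s$ or $\chi_s+W_s$. By (U1), applied to $P\chi_s$ and to $K_1$, its first chaos is bounded by $R_1L^{O(1)}/|k|$. So the region $|k|\le\kappa$ contributes negligibly to $\la v,U\ra$. Cauchy--Schwarz on the remaining $O(m)$ shells gives
\[
|\la v-f_s,U\ra|=O(\sqrt m\,\|PU\|)+\negl .
\]
Testing the equation for $\chi_s$ with $\chi_s$ now shows that $\|P\chi_s\|^2\lesssim\sqrt\ell$. Add that equation to \eqref{eq:Ws} and test with $U=\chi_s+W_s=\Pi_RU$. Since $\sqrt\mu\,\chi_s\approx0$, we obtain
\[
\la f_s,U\ra=\tfrac12\|PU\|^2+\mu\|W_s\|^2+\negl .
\]
Hence $-o(\sqrt\ell)\le D(s)+\la v,W_s\ra\lesssim\sqrt\ell$. It remains to average over $s$.
\end{proof}

\subsection{Screening the charge}

The charge $Y'+Y''$ need not vanish at $P=0$, so we cannot yet write it as the divergence of a local flux. We cancel it using one additional particle of much smaller momentum. Define
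\[
u(k)=\frac{(\beta_{21\ell}-\beta_{20\ell})(k)}{|k|}\Big(\hat k\hat k^T-\tfrac12\mathrm{Id}\Big),\qquad h=wu\in\F_1 .
\]
The matrix $u$ is even and has zero angular mean. Moreover
\begin{equation}\label{eq:h}
\|u\|_2^2\lesssim\ell,\qquad P\cdot h=\tfrac12(f_{21\ell}-f_{20\ell}).
\end{equation}

\begin{lemma}\label{lem:screen}
Let $Y$ be a $4\ell$-local charge without first chaos. Put
\[
\psi=-|P|^{-1}u(P)Y,\qquad Y^\sharp=h\dm Y-a^*\cdot P\psi .
\]
These are a $21\ell$-local potential and charge, and
\begin{gather*}
H\psi\simeq-h\dm Y+Y^\sharp+\tfrac12P^2\psi,\\
\|P\psi\|+[Y^\sharp]\lesssim\sqrt\ell\,[Y]+\negl,\qquad[\1_{|P|\le e^{-21\ell-m}}Y^\sharp]=\negl .
\end{gather*}
\end{lemma}

\begin{proof}
Locality follows from the rules stated before Lemma~\ref{lem:flux}, and $\|P\psi\|\lesssim\|u\|_2[Y]$. Assume $Y\in\F(R)$ with $R=e^{4\ell+O(m)}$, and let $\kappa=e^{-10\ell}$.

For the equation we need $a\psi\approx0$. With $p'=k_2+\dots+k_n$, the kernel of $a\psi$ at $k_{2:n}$ is
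\[
-\sqrt n\int v(p-p')\,\frac{u(p)}{|p|}\,Y(p-p',k_{2:n})\,dp .
\]
Let $y=\|Y(\cdot,k_{2:n})\|_2$. Then $|Y|\lesssim Ry$ and $|\nabla_{k_1}Y|\lesssim R^2y$. The function $u(p)/|p|$ has integral zero and $L^1$ norm $O(L)$, and is supported on $|p|\le e^{-20\ell}$. For $|p'|\ge\kappa$ the kernel is therefore $O(\sqrt nLe^{-20\ell}(R/\kappa+R^2)y)$. For $|p'|<\kappa$ it is $O(\sqrt nLRy)$, and $\int_{|p'|<\kappa}y^2\lesssim\kappa^2R^2\|Y\|^2$ because $n\ge2$. Both contributions are negligible.

Next we bound $[Y^\sharp]$. By (U2), we may delete from $Y$, at negligible cost, the configurations having a momentum in any one disc of radius $2\kappa$. If the disc is centred at $0$, the particle of $h$ becomes identifiable, and $[h\dm Y]\lesssim\|h\|[Y]+\negl$. Now let $E$ lie in a disc of radius $\kappa$. Only momenta in the doubled disc are created in $\1_E(P)a^*\cdot P\psi$, so the same deletion removes the factor $n+1$ from \eqref{eq:CS}. The canonical commutation relations and (U3) give $\|a^*\cdot P\psi\|\lesssim\|P\psi\|+\negl$. Hence $[a^*\cdot P\psi]\lesssim\|P\psi\|+\negl$.

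Finally,
\[
Y^\sharp=\int a_k^*\,w(k)\big(u(k)+\hat k\cdot\hat P\,u(P)\big)Y\,dk .
\]
The bracket vanishes at $P=-k$. For $|P+k|\le e^{-21\ell-m}$ it is $O(e^{-21\ell-m}|k|^{-2})$ and is supported on $|k|\gtrsim e^{-21\ell}$. This majorant has $L^2(dk)$ norm $O(e^{-m})$, and \eqref{eq:CS} gives the last claim.
\end{proof}

The direct way to write $Y^\sharp$ as a divergence uses a flux of squared norm of order $\ell[Y^\sharp]^2$. The correctors of Corollary~\ref{cor:first} allow us to gain a factor $\sqrt\ell$.

\begin{lemma}\label{lem:dress}
Let $Y$ be as in Lemma~\ref{lem:screen}. There are a $21\ell$-local potential $\psi'$ without first chaos and a $21\ell$-local flux $Z$ such that
\[
H\psi'\simeq-h\dm Y+P\cdot Z,\qquad\|Z\|\lesssim\ell^{3/4}[Y]+\negl .
\]
If $Y$ is $1$-marked, then $Z$ is $2M$-marked.
\end{lemma}

\begin{proof}
Let $s_j=2^{-j}(21\ell+m)$ for $0\le j\le j_*$, where $s_{j_*}\in[L^{1/3},2L^{1/3})$. For $1\le j\le j_*$ put
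\[
h_j=\frac P{|P|^2}(\beta_{s_{j-1}}-\beta_{s_j})(P)\,Y^\sharp,\qquad h_*=\frac P{|P|^2}\beta_{s_{j_*}}(P)\,Y^\sharp .
\]
By Lemma~\ref{lem:screen}, $Y^\sharp\simeq P\cdot(h_*+\sum_jh_j)$. Each $h_j$ is a $21\ell$-local flux supported on $|P|\le e^{-s_j}$. We have $\|h_j\|^2\lesssim s_j[Y^\sharp]^2$ and $\|h_*\|^2\lesssim L^{1/3}[Y^\sharp]^2$.

Let $(\phi_j,I_j)$ be the $(s_j/2)$-corrector of Corollary~\ref{cor:first}, and split it into odd and even chaoses. The operator $H-\frac12P^2$ changes the parity, and $f_{s_j/2}$ is odd. Hence
\[
H\phi_j^{\rm odd}=P\cdot\tilde I_j,\qquad\tilde I_j=I_j^{\rm even}+\tfrac12P(\phi_j^{\rm odd}-\phi_j^{\rm even}).
\]
Here $\|\tilde I_j\|^2\lesssim\sqrt{s_j}$ and $d_j:=\la v,\phi_j^{\rm odd}\ra\asymp\sqrt{s_j}$. Since $s_j\gg m$, Lemma~\ref{lem:two} gives
\[
H(h_j\dm\phi_j^{\rm odd})\simeq d_jP\cdot h_j+P\cdot(h_j\dm\tilde I_j),\qquad
d_j^{-1}\|h_j\dm\tilde I_j\|\lesssim s_j^{1/4}[Y^\sharp]+\negl .
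\]
With $\psi$ from Lemma~\ref{lem:screen}, set
\[
\psi'=\psi-\sum_jd_j^{-1}h_j\dm\phi_j^{\rm odd},\qquad Z=\tfrac12P\psi+h_*-\sum_jd_j^{-1}h_j\dm\tilde I_j .
\]
The equation holds, and the norm bound follows by summing a geometric series. The flux $h_*$ is local by Lemma~\ref{lem:flux}.

The map $Y\mapsto Z$ is linear and is composed of multipliers in $P$ and creations of at most $M+2$ particles. By \eqref{eq:wick} its norm from $[\cdot]$ to $\|\cdot\|$ is $e^{O(\log^3L)}$ on all vectors of moderate order, local or not. This proves the statement on marks.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:improve}}

By Lemmas~\ref{lem:cell} and \ref{lem:two} and by \eqref{eq:h},
\[
H(h\dm W)\simeq-P\cdot(h\dm\bar J)+h\dm(Y'+Y'')+\tfrac\sigma2(f_{21\ell}-f_{20\ell}).
\]
Apply Lemma~\ref{lem:dress} to $Y'$ and to $Y''$. Let $Z',Z''$ be the resulting fluxes and $\psi'$ the sum of the two potentials. Then $H\Psi\simeq P\cdot K$, where
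\[
\Psi=h\dm W+\psi'-\tfrac\sigma2(\chi_{21\ell}-\chi_{20\ell}),\qquad
K=-h\dm\bar J+Z'+Z''-\tfrac\sigma2(J_{21\ell}-J_{20\ell}).
\]
Both are $21\ell$-local, and $\|K\|^2\lesssim\ell^{3/2}$ by \eqref{eq:tensor} and \eqref{eq:ext}. Let
\[
\Delta=\tfrac12\big(D(21\ell)-D(20\ell)\big)\asymp\sqrt\ell .
\]
Only the last term of $\Psi$ has a first chaos, so $\la v,\Psi\ra=-\sigma\Delta+o(\ell)$.

We now compute $\la J_{21\ell},K\ra$. By \eqref{eq:ext} and Lemma~\ref{lem:mark}, $\la J_{21\ell},Z'\ra=o(\ell)$. The same holds for $Z''$, because $\|Z''\|=o(\ell^{3/4})$. The particle of $h$ has smaller momentum than all particles of $G_s$ for $s\le3\ell$. Since
$w(0)^2\int_0^{2\pi}\hat k\hat k^T(\hat k\hat k^T-\frac12\mathrm{Id})=\frac g2\,\mathrm{Id}$, formula \eqref{eq:prod} gives
\[
\la G_{21\ell},h\dm G_s\ra=\Big(\frac g2\int_{20\ell}^{21\ell}\frac{dr}{D(r)}\Big)\frac{D(s)}{D_0}+o(\sqrt\ell)=\Delta\frac{D(s)}{D_0}+o(\sqrt\ell).
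\]
By \eqref{eq:tensor} and \eqref{eq:ext}, we conclude that
\[
\la J_{21\ell},K\ra=-\delta\Delta(\bar D+\sigma)+o(\ell).
\]

For $\theta\in[0,1]$ and $t=\theta/\sqrt\ell$, consider the pair $(\chi_{21\ell}+t\Psi,\,J_{21\ell}+tK)$. It satisfies the equation of a $21\ell$-corrector, and its diffusivity is
\[
D'=D(21\ell)-t\sigma\Delta+o(\sqrt\ell).
\]
Since $D(21\ell)^2/(42g\ell)\in[0.9,1.1]$, the required bounds on $D'$ hold when $\theta$ is below a constant. Moreover
\[
\|J_{21\ell}+tK\|^2-\delta D'=-t\delta\Delta(2\bar D+\sigma)+t^2\|K\|^2+o(\sqrt\ell).
\]
By Lemma~\ref{lem:cell}, $2\bar D+\sigma\gtrsim\sqrt\ell$. The right hand side is thus at most $\sqrt\ell\,(-c_1\theta\delta+C_1\theta^2+o(1))$. Taking $\theta$ to be a small multiple of $\delta$ completes the proof.\qed

\section{The invariance principle}\label{sec:5}

\subsection{Moment bounds}

\begin{proposition}\label{prop:mom}
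For $p\ge4$, $\gamma\le\gamma_0$ and $t\ge0$, we have $\|X_t\|_{L^p}\lesssim_p\sqrt t\,\varsigma_\gamma(t)$.
\end{proposition}

\begin{proof}
For bounded $t$ this follows from stationarity. So let $t=1/\lambda$ be large, and let $(\chi,J)$ be the $\ell_*$-corrector of Corollary~\ref{cor:first}. For vectors of order $O(M)$, Gaussian hypercontractivity bounds the $L^p$ norm by $e^{O(\log^2L)}$ times the $L^2$ norm. Negligible vectors of this order are therefore negligible in every $L^p$.

We first claim that every $\ell_*$-local flux $K\in L^2(\mathbb Q)$ of order $O(M)$ satisfies
\begin{equation}\label{eq:lln}
\Big\|\frac1t\int_0^t|K(\eta_s)|^2ds\Big\|_{L^{p/2}}\le\|K\|^2+\negl .
\end{equation}
Choose $\tilde K\in\F(R)$ with $\tilde K\approx K$, and let $\Xi=|\tilde K|^2-\|\tilde K\|^2$. This is a centred function of the white noise in the disc of radius $R$, so $\Xi\in\F(R)$. Also $|K|^2\approx\|K\|^2+\mathcal E\Xi$. By (U1), $\|\mathcal E\Xi\|_-\le Re^{O(\log^2L)}$. Since $R/\sqrt t=\negl$, the case $p=2$ of \eqref{eq:trick} shows that the time average of $\mathcal E\Xi$ is negligible in $L^2$. In every $L^r$ it is $e^{O(\log^2L)}$, and interpolation gives \eqref{eq:lln}.

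Let $\varphi=(2\lambda+P^2)^{-1}P\cdot J$. By (U1), $J$ is negligible on $|P|\le e^m\sqrt\lambda$. Hence $P\varphi\approx J$ and $\sqrt\lambda\,\varphi\approx0$. The drift of $X$ is $-iv(\eta_s)$, and
\[
v=(v-f_{\ell_*})+H\chi-P^2\varphi-2\lambda\varphi .
\]
We bound the time integral of each term in $L^p$. By \eqref{eq:trick}, the first contributes $O(\sqrt t\,\gamma L^{1/8})$. The last contributes $\sqrt t\cdot\negl$. By \eqref{eq:ito}, $\int_0^tH\chi$ is a martingale with bracket $\int_0^t|P\chi|^2$, plus boundary terms of size $\sqrt t\cdot\negl$. Since $P^2=H+H^*$, the integral $\int_0^tP^2\varphi$ is the sum of a forward and a backward martingale, each with bracket $\int_0^t|P\varphi|^2$. The Burkholder--Davis--Gundy inequality and \eqref{eq:lln} bound all three martingales by $C_p\sqrt{tD_*}$. Finally $\gamma^2L^{1/4}\lesssim D_*\asymp\varsigma_\gamma^2(t)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

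Passing to subsequences, we may assume that either $\gamma\to0$ or $\gamma\ge\gamma_1>0$. In the first case the correctors of Corollary~\ref{cor:first} already satisfy the hypothesis of Theorem~\ref{thm:crit}.

In the second case, fix an integer $I\ge2$. Start from the corrector of Corollary~\ref{cor:first} at scale $21^{-I}L/I$. Its defect is at most $\delta_*-1$, for some $\delta_*$ independent of $I$. Apply Proposition~\ref{prop:improve} $I$ times, decreasing $c$ if necessary so that $x\mapsto x-cx^2$ is increasing on $[0,\delta_*]$. We obtain an $(L/I)$-corrector with $D^2\le4gL/I$ and $\limsup\delta\le1/(cI)$. Corollary~\ref{cor:ext} extends it to an $\ell_*$-corrector with the same limiting defect and with
\[
D^2=2gL\big(1+O(1/I)+o(1)\big).
\]
Since $I$ is arbitrary, Theorem~\ref{thm:crit} applies.

This proves the convergence of the finite dimensional distributions. Under the annealed law $X$ has stationary increments, and $\varsigma_\gamma$ is increasing. So Proposition~\ref{prop:mom} gives
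\[
\mathbf E|X_t^\eps-X_s^\eps|^p\lesssim_{p,T}|t-s|^{p/2},\qquad s,t\le T .
\]
Kolmogorov's criterion yields tightness, and uniform integrability yields the convergence of moments. For fixed $\gamma$ we conclude that $\mathbf E|X_t|^2\sim2t\varsigma^2_\gamma(t)\sim2\gamma\pi^{-1/2}t\sqrt{\log t}$.\qed

\appendix
\section{Integral estimates: proof of Proposition~\ref{prop:chain}}\label{app}

Write $z_1=k_1$, $z_j=k_j+q_{j-1}/2$ and $D_k=D(\log\frac1{|k|})$. On the support of $A_n$, both $|k_j|$ and $|q_j|$ lie in $[0.95|z_j|,1.05|z_j|]$, and $|k_{j+1}|\ge9.5|q_j|$. In particular the momenta are ordered, so norms can be computed from the kernels $A_n$ without symmetrisation. We use throughout that $D'=g/D$ on $(b,\infty)$, that $D\ge\frac12$, and that $w(k)=w(0)+O(\gamma|k|)$.

\subsection{Norms and locality}

With $z=k+q/2$, we have
\[
\frac{|k+q|^2c(k,q)^2}{|q|^2}\le w(0)^2\Big(1+C|z|+C\frac{|q|}{|z|}\Big)\frac{(\hat q\cdot\hat z)^2\alpha(z)^2}{|z|^2} .
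\]
Let $e(s)ds$ be the image of $\sum_n|q_n|^2|A^1_n|^2dk_{1:n}$ under $s=\log\frac1{|z_n|}$, and let $E(s)=1+\int_s^\infty e$. The density $e$ is supported in $[b,b'+1]$. Integrating over the angle of $z_n$ gives
\[
e(s)\le\frac g{D(s)^2}\Big((1+Ce^{-s})E(s)+C\int_s^\infty e^{s-s'}e(s')\,ds'\Big).
\]
This first shows that $e\lesssim gD^{-2}E$. Inserting that bound in the integral, we get
\[
-\frac{E'}{E}\le\frac g{D^2}\Big(1+Ce^{-s}+\frac{Cg}{D^2}\Big).
\]
Since $gD^{-2}=(\log D)'$ and $\int_b^\infty g^2D^{-4}\lesssim1$, it follows that
\begin{equation}\label{eq:E}
E(s)\lesssim D(b')/D(s),\qquad\|G\|^2\lesssim D(b')/D_0 .
\end{equation}

Replacing each factor by the majorant $C\gamma|q|/(D_z|z|^2)$ bounds the squared norm of the $n$-th chaos of $G$ by $(C\log L)^n/n!$. For $n=M$ this is at most $L^{-10}$. Differentiating the kernel in one momentum costs a factor $O(Me^{b'})$ against the same majorant. Hence $\||x_1|P\phi\|\le e^{b'}L^{O(1)}$. Also $\|\phi\|\lesssim e^{b'}\|P\phi\|$, so $\phi$ is a $b'$-local potential. The formula for $\la v,\phi\ra$ follows by passing to polar coordinates.

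Suppose now that $\gamma\asymp1$ and $b\asymp D_0^2\asymp L$. The $n$-th chaos of each of the two vectors in \eqref{eq:prod} then has squared norm at most $C^n/n!$, so it suffices to treat a fixed $n$. Both kernels are bounded by $\prod_iC/(\sqrt L|k_i|)$ and are supported where $b-1\le\log\frac1{|k_i|}\le b'+2$. Where all the ratios $|k_{i+1}|/|k_i|$ exceed $L$, they differ by $o(1)$ times this bound. The remaining region contributes $O(\log L/L)$ to the squared norms. This proves \eqref{eq:prod}.

\subsection{The equation}

We expand the left hand side of \eqref{eq:chain} as $D_0P^2\phi+P\cdot a\phi-a^*\cdot P\phi$. Call a term $r$ an \emph{error} if $\||P|^{-1}r\|^2\lesssim\gamma^2D(b')/D_0$. We will take $J'$ to be $P|P|^{-2}$ applied to the sum of the errors. All errors except the last one below are supported on $|P|\gtrsim e^{-b'}$.

\emph{Annihilation of $k_i$ with $i<n$.} The total momentum remains comparable to $|q_n|$. Test the corresponding part of $a\phi$ against a unit vector, and apply Cauchy--Schwarz with the weights $|k_i|/|q_n|$. Since $\sum_i|k_i|\lesssim|q_n|$ and $\int_{|k|\lesssim|q|}(|k||q|)^{-1}dk\lesssim1$, the result is $O(\gamma\|G\|)$. So this term is an error.

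\emph{Annihilation of the last particle.} For $q=q_n$,
\[
\int q\cdot v(k)\,c(k,q)\,dk=|q|^2\big(D_q-D_0+O(\gamma^2)\big).
\]
Together with $D_0P^2\phi$, these terms give the kernels $D_{q_n}|q_n|^2A_n$ up to an error. For $n=M$ the annihilation term is missing, but the discrepancy is an error because the $M$-th chaos of $G$ has squared norm at most $L^{-10}$. The kernel for $n=1$ is exactly $f_{b'}-f_b$.

\emph{Creation of $k$ with $|k|\ge9|q_n|$.} Here $\beta_{b'}(k)=1$. With $q=q_n$,
\[
D_{k+q}|k+q|^2c(k,q)-q\cdot v(k)=-q\cdot v(k)\beta_b(k)+O(\gamma|q|^2/|k|).
\]
The new momentum dominates, so the remainder is an error. Replacing $\beta_b(k)\1_{|k|\ge9|q|}$ by $\beta_{b-5}(k)$ affects a bounded number of shells, and is also an error. Creation from the $M$-th chaos is an error as before. With the kernel for $n=1$, we have obtained $f_{b'}-G\dm f_{b-5}$ up to errors.

\emph{Creation of $k$ with $|k|<9|q_n|$.} Let $K\asymp|q_n|$ be the largest modulus of a momentum in the resulting configuration. On $|P|\ge K/100$, apply Cauchy--Schwarz over the choice of the new particle, with the weights $|k_i|/K$. The two bounds used for annihilation show that this part is an error.

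It remains to treat the nuisance region $|P|<K/100$. There the new momentum and the last momentum of $A_n$ are the two largest, and they are comparable. Call them $k$ and $k'$, and let $q=q_{n-1}$. Either one can be the new particle, so the kernel is $-A_{n-1}\mathsf b$, where
\[
\mathsf b=v(k')\cdot(k+q)\,c(k,q)+v(k)\cdot(k'+q)\,c(k',q).
\]
For $n=1$ one sets $q=0$ and reads $A_0\varpi_q(z)$ as $z\alpha(z)/|z|^4$. Let $p=k+k'+q$ and $z=k+q/2$. Then $\hat k'\cdot(k+q)=-|k'|+O(|p|)$, and symmetrically for $k$. By \eqref{eq:amp},
\[
\mathsf b=-w(k)w(k')|k||k'|\big(\varpi_q(z)+\varpi_q(p-z)\big)+O\Big(\frac{\gamma^2|p||q|}{D_k|k|^2}\Big).
\]
The function $\varpi_q$ is odd and $|\nabla\varpi_q(z)|\lesssim|q|/(D_z|z|^4)$. So the first term obeys the same bound as the second. Divide by $|p|$, square, and integrate over $|p|\lesssim|k|$ and $|k|\gtrsim|q|$. By \eqref{eq:E}, the sum over $n$ is at most a constant times
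\[
\gamma^4\int_{b-1}^{b'+2}\frac{D(b')}{D(s)^3}\,ds\lesssim\gamma^2\frac{D(b')}{D_0}.
\]
So this term is an error as well. Since $|k|\gtrsim e^{-b'}$, restricting the integral to $|p|\le e^{-b'-m}$ gains a factor $e^{-2m}$. This completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{APP} D.~J. Amit, G. Parisi, L. Peliti. Asymptotic behavior of the ``true'' self-avoiding walk. \emph{Phys. Rev. B} 27 (1983).
\bibitem{ABK} S. Armstrong, A. Bou-Rabee, T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.
\bibitem{CG} G. Cannizzaro, H. Giles. An invariance principle for the $2d$ weakly self-repelling Brownian polymer. arXiv:2403.06730.
\bibitem{CHT} G. Cannizzaro, L. Haunschmid-Sibitz, F. Toninelli. $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF. \emph{Ann. Probab.} 50 (2022).
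\bibitem{CKM} G. Cannizzaro, T. Klose, Q. Moulard. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945.
\bibitem{CMT} G. Cannizzaro, Q. Moulard, F. Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344.
\bibitem{CMOW} G. Chatzigeorgiou, P. Morfe, F. Otto, L. Wang. The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. arXiv:2212.14244.
\bibitem{DR} R. Durrett, L.~C.~G. Rogers. Asymptotic behavior of Brownian polymers. \emph{Probab. Theory Related Fields} 92 (1992).
\bibitem{GG} H. Giles, L. Gr\"afner. Construction of the 1d self-repelling Brownian polymer. arXiv:2509.05286.
\bibitem{GJ} M. Gubinelli, M. Jara. Regularization by noise and stochastic Burgers equations. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).
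\bibitem{HTV} I. Horv\'ath, B. T\'oth, B. Vet\H o. Diffusive limits for ``true'' (or myopic) self-avoiding random walks and self-repellent Brownian polymers in $d\ge3$. arXiv:1009.0401.
\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Comm. Math. Phys.} 244 (2004).
\bibitem{MOW} P. Morfe, F. Otto, C. Wagner. The Gaussian free-field as a stream function: continuum version of the scale-by-scale homogenization result. arXiv:2404.00709.
\bibitem{Mou} Q. Moulard. Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847.
\bibitem{NRW} J.~R. Norris, L.~C.~G. Rogers, D. Williams. Self-avoiding random walk: a Brownian motion model with local time drift. \emph{Probab. Theory Related Fields} 74 (1987).
\bibitem{TTV} P. Tarr\`es, B. T\'oth, B. Valk\'o. Diffusivity bounds for 1D Brownian polymers. arXiv:0911.2356.
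\bibitem{TV} B. T\'oth, B. Valk\'o. Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. arXiv:1012.5698.
\end{thebibliography}

\end{document}
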